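\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Uniqueness in convex planar domains]{Uniqueness of the positive solution of $-\Delta u+\lambda u=u^p$ in convex domains of $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the problem
\[
-\Delta u+\lambda u=u^p\ \text{ in }\Om,\qquad u>0\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om
\]
has exactly one solution for all $p>1$ and $\lambda>0$, whenever $\Om\subset\R^2$ is smooth, bounded and convex. This extends to $\lambda>0$ the recent solution of Dancer's conjecture for the planar Lane--Emden equation.
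\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This paper deals with the number of solutions of
\begin{equation}\label{pb}
\begin{cases}
-\Delta u+\lambda u=u^p&\text{in }\Om\\
u>0&\text{in }\Om\\
u=0&\text{on }\partial\Om,
\end{cases}
\end{equation}
where $\Om\subset\R^2$ is a smooth bounded domain, $p>1$ and $\lambda>0$. A least energy solution always exists, and the question is whether there are others. From a very large literature we recall only what bears directly on our result.

In a disc every solution is radial by Gidas, Ni and Nirenberg \cite{gnn}, and the radial solution is unique by Kwong \cite{kw}. Dancer \cite{d88} showed that uniqueness can fail in nonconvex domains. It has been conjectured since the eighties that convexity is enough; see \cite{d88,ka}, and \cite{dis} for the problem with the linear term. For $\lambda>0$ this was known in special regimes, such as $p$ close to $1$ or large symmetric domains (see \cite{dgp,d95,dis}).

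For $\lambda=0$, Lin \cite{lin} proved uniqueness among least energy solutions, and De Marchis, Grossi, Ianni and Pacella \cite{dgip} proved uniqueness for large $p$. That case was completed very recently in two independent papers.

\begin{theorem}[\bf Chen, Luo, Peng, Zhong, Zhou \cite{cl}; Bartolucci, Cosentino, Dutta, Thizy \cite{bc}]\label{le}
If $\Om\subset\R^2$ is smooth, bounded and convex, $p>1$ and $\lambda=0$, then \eqref{pb} has exactly one solution.
\end{theorem}

In \cite{bc} no smoothness is needed. We prove the conjecture for every positive $\lambda$.

\begin{theorem}\label{main}
Let $\Om\subset\R^2$ be a smooth bounded convex domain, $p>1$ and $\lambda>0$. Then \eqref{pb} has exactly one solution. This solution is nondegenerate and has Morse index one, and its only critical point is a nondegenerate maximum.
\end{theorem}

The proofs of Theorem \ref{le} start from a \emph{model} solution, in another convex domain, with the same boundary flux as $u$. Following G\'alvez and Mira \cite{gm,mi}, they compare $u$ at each point with the unique dilate of the model that has the same value and gradient. We keep this scheme, but for $\lambda>0$ it meets two obstacles. There are no dilations, so an ordered family of models must be built in another way. Moreover, no model reaches the values of $(u,\nabla u)$ at which
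\[
P=\tfrac12|\nabla u|^2+\tfrac1{p+1}u^{p+1}-\tfrac\lambda2u^2
\]
is negative. Such values occur between distant peaks and at local minima, and cannot be excluded beforehand.

Our starting point is the vector field
\begin{equation}\label{T}
T=(u_{yy}u_x-u_{xy}u_y,\ u_{xx}u_y-u_{xy}u_x).
\end{equation}
Cabr\'e and Chanillo \cite{cc} and De Regibus, Grossi and Mukherjee \cite{dgm} use it for semi-stable solutions. Stability keeps the nodal lines of the directional derivatives free of singular points, so that $T$ vanishes only at the critical points of $u$, which are then counted through $T$. No solution of \eqref{pb} is semi-stable. However, $T$ itself provides a second operator $L^*$ which annihilates the directional derivatives, and the argument of \cite{cc,dgm} works as soon as $L^*$ is stable (Proposition \ref{closed}).

When $T$ has a single zero, its flow lines and their orthogonal trajectories are global coordinates. In these coordinates we find an explicit supersolution which takes the place of the dilations (Lemma \ref{Zlem}). This removes the first obstacle. For the second, we replace the index count of \cite{bc} by a maximum principle for the potential of the stress tensor, which can be continued across $\{P\le0\}$ (Lemma \ref{nomax}).

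Several ingredients are borrowed. The function $P$, the equation for the angle of $\nabla u$ and the hodograph transformation are classical (see \cite{sp,hn} for the first two). The use of the stress potential was suggested by the L\'opez--Ros deformation \cite{lr} and by Traizet's correspondence \cite{tr}. The proof of Lemma \ref{rad}(i) adapts the separation technique of \cite{et,ps,st}. The continuation in the flux comes from \cite{cl}, and the perturbation of flat boundary parts from \cite{cl,bc}. Theorem \ref{le} itself is not used. We do not treat domains with corners, negative $\lambda$, or higher dimensions.

Section \ref{s2} contains the properties of $T$ and the construction of the models. Theorem \ref{main} is proved in Section \ref{s3}.

\section{Preliminary results}\label{s2}

After rescaling we assume $\lambda=1$. We set
\[
m=p+1,\qquad f(t)=t^p-t,\qquad F(t)=\frac{t^m}m-\frac{t^2}2,
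\]
and denote by $t_*>1$ the positive zero of $F$. Fix $0<\delta<\min\{1,p-1\}$. An \emph{oval} is a bounded convex domain of class $C^{3,\delta}$ with boundary curvature $\kappa>0$.

In a $C^{3,\delta}$ domain, solutions of \eqref{pb} are analytic inside and $C^{3,\delta}$ up to the boundary, where $\nabla u\ne0$ by Hopf's lemma. Let $\mu_1<\mu_2$ be the first two Dirichlet eigenvalues of the form
\[
\cQ(\varphi)=\int|\nabla\varphi|^2-f'(u)\varphi^2 .
\]
Since $\cQ(u)<0$, we always have $\mu_1<0$.

We write $\perp$ for the rotation by $\pi/2$, $u_e=\nabla u\cdot e$, and
\[
g=|\nabla u|,\qquad P=\tfrac12g^2+F(u),\qquad \nu=-\nabla u/g=(\cos\theta,\sin\theta),\qquad\tau=\nu^\perp .
\]
The pair $(u(x),\nabla u(x))$ is the \emph{jet} of $u$ at $x$. We also regard $g,P,\nu,\tau$ as functions of a jet $(t,\xi)$.

\begin{lemma}\label{Tlem}
Let $u>0$ solve $-\Delta u=f(u)$ in a simply connected open set.
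\begin{enumerate}
\item[(i)] $T=-\nabla P$. Where $g\neq0$, we have $g^2\nabla\theta=T^\perp$, $\Delta g+f'(u)g=g|\nabla\theta|^2$ and $T\cdot\nu=\kappa g^2$, with $\kappa$ the curvature of the level line.
\item[(ii)] There is a map $X=X_u$, unique up to a constant, with
\begin{equation}\label{X}
DX=P\,\mathrm{Id}-\nabla u\otimes\nabla u .
\end{equation}
\item[(iii)] Where $P>0$, set
\[
L^*\eta=P^2\dv(P^{-2}\nabla\eta)+\Big(f'(u)-\frac{2\det D^2u}P\Big)\eta .
\]
Then $L^*u_e=0$ for every $e$, and $L^*g=g|\nabla\theta|^2$ where $g\ne0$.
\item[(iv)] If $T(x)=0$ and $\nabla u(x)\ne0$, then $u_e$ and $\nabla u_e$ vanish at $x$ for $e=\tau(x)$. At a critical point $DT=\det D^2u\,\mathrm{Id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T=(\Delta u\,\mathrm{Id}-D^2u)\nabla u$ and $T^\perp=D^2u\,\nabla u^\perp=u_x\nabla u_y-u_y\nabla u_x$. These identities and $\Delta(g\nu)+f'(u)g\nu=0$ give (i) and (iv), the latter as in \cite{dgm}. The rows of the matrix in \eqref{X} are curl free because $\nabla P+T=0$. Finally,
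\[
L^*\eta=\Delta\eta+f'(u)\eta+\frac2P\big(T\cdot\nabla\eta-\eta\det D^2u\big),
\]
and the last bracket vanishes for $\eta=u_e$ and $\eta=g$, since $D^2u\,T=\det D^2u\,\nabla u$.
\end{proof}

Let $u$ solve \eqref{pb} in an oval with support function $h$, and parametrize the boundary by $\theta$. A prime will denote the derivative along the boundary. The \emph{flux} of $u$ is
\[
k(\theta)=P/\kappa=\tfrac12g^2(h+h'').
\]
By \eqref{X}, the boundary values $\Gamma(\theta)$ of $X$ satisfy $\Gamma'=k\tau$. Hence $\Gamma$ is a closed convex curve and $k$ is \emph{centered}, that is, $\int k\nu\,d\theta=0$.

Suppose that two different solutions $u,v$ of the equation have the same jet at $x_0$. They are analytic and $|\Delta(u-v)|\le C|u-v|$, so
\begin{equation}\label{H}
u-v=H(x-x_0)+O(|x-x_0|^{d+1}),
\end{equation}
where $H\ne0$ is a homogeneous harmonic polynomial of degree $d\ge2$. The expansion can be differentiated.

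\begin{lemma}\label{contact}
Let $u,v$ be as above and $e\in\R^2$. Let $\Theta(t,\xi)$ be Lipschitz near their common jet, with $b\cdot\nabla_\xi\Theta\ge c>0$ a.e.\ for some vector $b$. If $X_v\cdot e+\Theta(v,\nabla v)$ is constant near $x_0$, then $\Phi=X_u\cdot e+\Theta(u,\nabla u)$ has no local maximum at $x_0$.
\end{lemma}

\begin{proof}
Take $x_0=0$. By \eqref{X} and \eqref{H}, $X_u-X_v$ is constant up to $O(|x|^d)$. Hence
\[
\Phi(x)-\Phi(0)=\Theta(v,\nabla v+\nabla H)-\Theta(v,\nabla v)+O(|x|^d).
\]
Along a ray on which $\nabla H$ is a positive multiple of $b$, this is at least $c'|x|^{d-1}-O(|x|^d)$ with $c'>0$.
\end{proof}

We now turn to radial solutions. For $a>t_*$ let $U_a(r)$ be the regular radial solution with $U_a(0)=a$. Along it $dP/dr=-g^2/r$, and we take $X=rP\nu$. Let $R_a\le\infty$ be the first radius at which $U_a$ or $P$ vanishes.

A critical point with $U_a>0$ and $P\ge0$ is a strict maximum, so $U_a'<0$ for $0<r\le R_a$. Let $t_0(a)$ be the limit of $U_a$ at $R_a$. If $R_a=\infty$ then $t_0(a)=0$, because $F(1)<0$. If $R_a<\infty$ and $t_0(a)=0$, we call $a$ a \emph{Dirichlet value}, and the flux of $U_a$ is $\rho(a)=R_aP(R_a)$.

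On $0<r\le R_a$, $r<\infty$, we regard $r,g,P$ as functions of $a$ and of the level $t=U_a(r)$. Denoting $\partial_a$ by a dot, we put
\[
w=\dot r,\qquad\omega=rg\dot g,\qquad w^*=\partial_a(rP)=Pw+\omega .
\]
The equation gives
\begin{equation}\label{ode}
\begin{gathered}
r_t=-\frac1g,\qquad (rg)_t=-\frac{rf}g,\qquad (rP)_t=\frac g2-\frac Fg,\qquad(r^2P)_t=-\frac{2rF}g,\\
w_t=\frac{\dot g}{g^2},\qquad w^*_t=Pw_t,\qquad\omega_t=-\frac{gw}r .
\end{gathered}
\end{equation}

\begin{lemma}\label{rad}
\begin{enumerate}
\item[(i)] $\dot g>0$ and $w^*>0$. In particular $w^*$ is strictly increasing in $t$.
\item[(ii)] Each jet with $t\ge0$ and $P>0$ is attained by exactly one of the functions $U_a(|x|)$, $|x|\le R_a$, at exactly one point. This point and $a=a(t,\xi)$ are $C^1$ functions of the jet.
\item[(iii)] The Dirichlet values form a half-line, on which $\rho(a)$ and $|U_a'(R_a)|$ increase from $0$ to $\infty$.
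\end{enumerate}
\end{lemma}

\begin{proof}
(i) As $t\uparrow a$ we have $w,\dot g\to+\infty$ and $\omega\to0$. Suppose that $t_1$ is the largest level at which $\dot g$ or $w^*$ vanishes. Then $w$ is increasing on $(t_1,a)$, and $w(t_1)<0$. Indeed, this follows from the equation for $\omega$ if $\omega(t_1)=0$, and from $w^*(t_1)=0$ otherwise. In both cases $w^*(t_1)=0$. Therefore $B=r^2P$ satisfies
\begin{equation}\label{B1}
\dot B=Bw/r\le0\quad\text{at }t_1 .
\end{equation}

Let $t_2=\max\{t_1,t_*\}$, $E=\partial_a\log(rg)=w/r+\dot g/g$ and $c=E(t_2)$. On $(t_2,a)$ we have $E_t=2f\dot g/g^3>0$. There also $(F/f)'>0$, because $F/f$ is the product of $t$ and a positive increasing function. Integrating $(B-2rgF/f)_t=-2rg(F/f)'$ and differentiating in $a$, we get
\begin{equation}\label{B2}
(\dot B-cB)(t_2)=2\int_{t_2}^a(E-c)\,rg\,(F/f)'\,dt>0 .
\end{equation}
If $t_2=t_1$, the left side equals $-B\dot g/g\le0$ by \eqref{B1}, a contradiction.

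So $t_1<t_2=t_*$. At $t_*$ we have $B=(rg)^2/2$, hence $\dot B=2cB$, and \eqref{B2} gives $c>0$. Since $w$ increases and $r$ decreases with $t$, we have $w/r<c$ on $[t_1,t_*]$. Thus
\[
(\dot B-cB)_t=-\frac{2rF}g\Big(\frac wr-\frac{\dot g}g-c\Big)\le0\quad\text{on }(t_1,t_*).
\]
Hence $\dot B-cB>0$ at $t_1$, against \eqref{B1}.

(ii) Fix $t\ge0$. The values $a>t$ for which $U_a$ reaches the level $t$ with $P>0$ form an open set, on which $P(t,a)$ is increasing in $a$. If $P(t,a)$ stays away from $\max\{0,F(t)\}$ and $a$ is bounded, then $r(t,a)$ is bounded, because $g^2\ge2P$ below the level $t_*$. By continuous dependence, $P(t,a)\to\max\{0,F(t)\}$ at any finite endpoint of a component. This cannot happen at a right endpoint.

As $a\to\infty$, $a^{-1}U_a(a^{-(p-1)/2}r)$ converges to the radial solution of $-\Delta V=V^p$ with $V(0)=1$, which has a simple first zero. So our set is a half-line, and $P(t,a)\to\infty$ and $\rho(a)\to\infty$. The regularity follows from the inverse function theorem. At $\xi=0$ one uses $\partial_aU_a(0)=1$ and $U_a''(0)\ne0$.

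(iii) Take $t=0$ in (ii) and note that $\dot\rho=w^*>0$. At the left endpoint $P(0,a)\to0$, while $B(0,a)\le B(t_*,a)$ stays bounded. Hence $\rho=\sqrt{BP}\to0$.
\end{proof}

We call a solution $v$ in an oval $D$ \emph{simple} if it has exactly one critical point $A$, which is nondegenerate, and $T\ne0$ in $\overline D\setminus\{A\}$. We place $A$ at the origin and put $t_A=v(A)$, $P_A=F(t_A)$.

By Lemma \ref{Tlem}, the flow of $\nabla P=-T$ enters $D$, preserves $\theta$ and converges to $A$. Hence $(P,\theta)$ are orthogonal coordinates on $\overline D\setminus\{A\}$, with range
\[
P_0(\theta)\le P<P_A,
\]
where $P_0=g^2/2>0$ is the boundary value of $P$. In these coordinates
\begin{equation}\label{xP}
x_P=-\frac{v_P}g\nu-\frac{v_\theta}{g^3}\tau,\qquad x_\theta=-\frac{v_\theta}g\nu+gv_P\tau,\qquad dP\,d\theta=g^2|\nabla\theta|^2dx .
\end{equation}
On $\partial D$ we have $v_\theta=-P_0'v_P$, and therefore
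\begin{equation}\label{kappa}
1/\kappa=c_0v_P/g^3,\qquad\text{where } c_0=g^4+P_0'^2 .
\end{equation}
Since $A$ is nondegenerate, $\varrho=\sqrt{P_A-P}$ and $\theta$ are polar-type coordinates near $A$. That is, $x/\varrho$ and $g/\varrho$ are smooth and nonzero up to $\varrho=0$.

For $P>0$ let $t^+(P)>t_*$ solve $F(t^+)=P$. For $0\le t\le t^+(P)$ set
\[
g_s=\sqrt{2(P-F(s))},\qquad J(P,t)=\int_0^tg_s\,ds .
\]
Define $W=(X-Px)\cdot\nu-J(P,v)$. From $d(X-Px)=-x\,dP+g\nu\,dv$ and \eqref{xP} we find
\begin{equation}\label{W}
W_P=-x\cdot\nu-J_P,\qquad W_{PP}=-J_{PP},\qquad W+W_{\theta\theta}=-J .
\end{equation}
Here the derivatives of $J$ are taken at fixed $t$ and evaluated at $t=v$.

Let $N=\beta J-PJ_P$, with the number $\beta$ chosen so that $N(P_A,t_A)=0$. Normalize $X$ so that the Steiner point of $\Gamma$ is the origin, and put
\[
Z=\beta W-PW_P-\beta\frac P{P_A}X(A)\cdot\nu,\qquad\cL=g^4\partial_P^2+\partial_\theta^2+1 .
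\]

\begin{lemma}\label{Zlem}
If $v$ is simple, then $0<\beta<1$ and:
\begin{enumerate}
\item[(i)] $\cL Z<0$ in $D\setminus\{A\}$;
\item[(ii)] $Z-PZ_P=\beta\,\Gamma\cdot\nu>0$ on $\partial D$;
\item[(iii)] $Z/\varrho$ is smooth in $(\varrho,\theta)$ up to $\varrho=0$, and positive there.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\beta=P_AJ_P/J>0$, evaluated at $(P_A,t_A)$. Let $\gamma=\beta-\frac12$ and $q(s)=\gamma sf(s)-F(s)$. An integration by parts gives
\begin{equation}\label{N}
N(P,t)=\gamma tg_t+\int_0^t\frac q{g_s}\,ds .
\end{equation}
Thus $S(P)=\int_0^{t^+(P)}q\,g_s^{-1}ds$ vanishes at $P_A$. Now
\[
q=\Big(\gamma-\frac1m\Big)sf+\Big(\frac12-\frac1m\Big)s^2,\qquad \int_0^{t^+}\frac{sf}{g_s}\,ds=\int_0^{t^+}g_s\,ds>0 .
\]
It follows that $\gamma<1/m$, so $\beta<1$, and that
\[
q(s)=\Big(\frac1m-\gamma\Big)s^2\big(t_c^{m-2}-s^{m-2}\big)\qquad\text{with }1<t_c<t_A .
\]
In particular the function
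\[
b(s)=-\frac qf=\Big(\frac1m-\gamma\Big)\,s\,\frac{s^{m-2}-t_c^{m-2}}{s^{m-2}-1}
\]
is positive and increasing for $s>t_c$. For $P>\max\{0,F(t_c)\}$, taking $z=g_s$ as variable on $s>t_c$,
\[
S(P)=\int_0^{t_c}\frac q{g_s}\,ds-\int_0^{g_{t_c}}b\big(s(z)\big)\,dz,\qquad F(s(z))=P-\frac{z^2}2 .
\]
So $S$ is smooth and decreasing in this range, and $S(P)\ge0$ for $P\le P_A$.

(i) By \eqref{W}, $\cL W=-J-g^4J_{PP}$ and $\cL W_P=-J_P-g^4J_{PPP}$. In the second formula the terms containing $v_P$ cancel, because $J_t=g$ and $J_{PPt}=-g^{-3}$. The last term of $Z$ is annihilated by $\cL$. Hence, by \eqref{N} and with $t=v$,
\[
-\cL Z=N+g^4N_{PP}=\int_0^tq\,\big(g_s^{-1}+3g^4g_s^{-5}\big)\,ds .
\]
This is positive if $t\le t_c$. If $t>t_c$, we use $f\,ds=-g_s\,dg_s$ and the monotonicity of $b$ to get
\[
3g^4\int_0^t\frac q{g_s^5}\,ds>-3g^4b(t)\int_{t_c}^t\frac f{g_s^5}\,ds>-b(t)g
\]
and
\[
\int_0^t\frac q{g_s}\,ds=S(P)+\int_t^{t^+}\frac{bf}{g_s}\,ds\ge S(P)+b(t)g .
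\]
Adding these, $-\cL Z>S(P)\ge0$.

(ii) We have $Z-PZ_P=\beta(W-PW_P)+P^2W_{PP}$, and $J$ vanishes identically for $t=0$. The claim follows from \eqref{W}.

(iii) By \eqref{W},
\[
Z=\Big(\beta X-\beta\frac P{P_A}X(A)+(1-\beta)Px\Big)\cdot\nu-N,\qquad N=\gamma vg+S(P)+\int_0^gb(s(z))\,dz .
\]
Both are smooth in $(\varrho,\theta)$. Since $\gamma t+b=F/f$ and $X=X(A)+P_Ax+O(|x|^3)$,
\[
Z=P_A\,g\,\Big[\nu\cdot\big(-D^2v(A)\big)^{-1}\nu-\frac1{f(t_A)}\Big]+O(g^2).
\]
The bracket is positive, because $-D^2v(A)$ is positive definite with trace $f(t_A)$.
\end{proof}

Next we linearize. Let $v_s$ be a $C^1$ family of solutions with $v_0=v$ simple, and let $X_s$ be their potentials. At $s=0$ put
\[
\phi=\partial_sv_s,\qquad w=\phi/g,\qquad y=w_P,\qquad w^*=\nu\cdot\partial_sX_s+(P-g^2)w,\qquad\eta=gw^* .
\]
For the family $U_a$, the quantities $w$, $w^*$ and $\omega=g^4y$ are those of Lemma \ref{rad}.

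Let $\dot v$ and $\zeta$ be the $s$-derivatives of $v_s$ and $W_s$ at fixed $(P,\theta)$. The definition of $W$ and \eqref{W} give
\[
\zeta=w^*-Pw,\qquad\zeta_P=-w,\qquad\zeta_{PP}=\dot v/g^3,\qquad\zeta+\zeta_{\theta\theta}=-g\dot v .
\]
Consequently
\begin{gather}
\dot v=-g^3y,\qquad w^*_P=Py,\qquad(g^4y)_P+w_{\theta\theta}+w=0,\label{lin}\\
(P^{-2}g^4w^*_P)_P+P^{-2}(w^*_{\theta\theta}+w^*)=0 .\label{dual}
\end{gather}
The function $\eta=-\nabla v\cdot\partial_sX_s+(P-g^2)\phi$ is smooth in $D$, and $\eta(A)=P_A\phi(A)$. By \eqref{xP} and Lemma \ref{Tlem}(iii), equation \eqref{dual} says that $L^*\eta=0$.

A \emph{model} is a simple solution such that $Z>0$ in $\overline D\setminus\{A\}$ and $\mu_2>0$. By Lemma \ref{Tlem}(iv) and Lemma \ref{Zlem}(iii), a solution in an oval which is $C^2$-close to a model is a model.

Let $v$ be a model. Pull the problem back by $C^{1,\delta}$ diffeomorphisms which depend affinely on $h$ and match the boundary points $h\nu+h'\tau$. Since $v$ is nondegenerate, the implicit function theorem and the Schauder theory in divergence form give a locally unique solution for each nearby support function $h\in C^{2,\delta}$. The flux $k(h)\in C^{0,\delta}$ is of class $C^1$ in $h$.

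A variation $\dot h$ produces a solution $\phi\in C^{2,\delta}(\overline D)$ of $\Delta\phi+f'(v)\phi=0$. On $\partial D$ we have
\[
w=\dot h,\qquad w^*=\dot\Gamma\cdot\nu,\qquad \dot P_0=-\dot v/v_P=g^3y/v_P .
\]
So \eqref{kappa} yields
\begin{equation}\label{kdot}
\dot k=c_0y+P_0(\dot h+\dot h'') .
\end{equation}

\begin{lemma}\label{pos}
At a model, $h\mapsto k$ is a local diffeomorphism from support functions modulo translations onto centered functions. If $\dot k>0$, and $X_s$ is normalized so that the convex curve $\dot\Gamma$ surrounds the origin, then $y>0$ and $w^*>0$ in $\overline D\setminus\{A\}$, and $\phi(A)>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\dot k\ge0$ implies $y\ge0$.}
By \eqref{lin}, $y$ solves the adjoint equation $(g^4y)_{PP}+y_{\theta\theta}+y=0$. Therefore the field
\[
\mathbf V=\big(Z(g^4y)_P-g^4yZ_P,\ Zy_\theta-yZ_\theta\big)
\]
in the $(P,\theta)$ plane has divergence $-y\cL Z$. On the boundary let $\mathcal F=(g^4y)_P-P_0'y_\theta$. Differentiating $\dot h(\theta)=w(P_0(\theta),\theta)$ twice and using \eqref{lin}, we get $\dot h+\dot h''=(P_0'y)'-\mathcal F$. By \eqref{kdot},
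\begin{equation}\label{bc}
\mathcal F=(P_0'y)'+\frac{c_0y-\dot k}{P_0}.
\end{equation}

Let $\chi_\eps$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-\eps]$ and to $0$ on $[0,\infty)$, with $|\chi_\eps'|\le2/\eps$. Since $Z>0$, away from $A$ we have
\[
\chi_\eps'(y)\,\nabla y\cdot\mathbf V\le C|\nabla y|\,1_{\{-\eps<y<0\}} .
\]
Integrate $\dv(\chi_\eps(y)\mathbf V)$ over $\{P_0<P<P_1\}$, let $\eps\to0$, and then let $P_1\to P_A$. Both $Z$ and $g^4y$ are $\varrho$ times a smooth function of $(\varrho,\theta)$. Hence the first component of $\mathbf V$ is $O(\varrho)$, and the term on $P=P_1$ disappears. We obtain
\[
-\int_{\partial D\cap\{y<0\}}\big[Z\mathcal F-y(g^4Z_P-P_0'Z_\theta)\big]\,d\theta\le-\iint_{\{y<0\}}y\,\cL Z\,dP\,d\theta .
\]
Insert \eqref{bc} and integrate the term $Z(P_0'y)'$ by parts. The left side becomes
\[
\int_{\partial D\cap\{y<0\}}\frac{c_0|y|(Z-PZ_P)+Z\dot k}{P_0}\,d\theta ,
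\]
which is nonnegative by Lemma \ref{Zlem}(ii). By Lemma \ref{Zlem}(i), the right side is negative unless $y\ge0$.

\emph{Step 2: invertibility.}
If $\dot k=0$, Step 1 applied to $\pm\dot h$ gives $y=0$. Then $\dot h+\dot h''=0$ by \eqref{kdot}, so $\dot h$ is a translation. The operator \eqref{kdot} is a compact perturbation of $P_0(\partial_\theta^2-1)$, hence Fredholm of index zero. Its kernel has dimension two and its range consists of centered functions. So the range is the whole space of centered functions.

\emph{Step 3: strict inequalities.}
Let $\dot k>0$. Then $y\not\equiv0$, so $y>0$ inside by the strong maximum principle. At a boundary zero of $y$ we would have $y'=0$ and $\mathcal F=c_0y_P\ge0$, against \eqref{bc}. Next, $w^*$ is positive on $\partial D$ and increasing in $P$.

Since $\phi/g$ is increasing in $P$, we have $\phi(A)\ge0$. Suppose $\phi(A)=0$. Subtracting some $v_e$, which does not change $y$, we may assume $\nabla\phi(A)=0$. Then $w\to0$ at $A$, so $\phi<0$ elsewhere. This contradicts the strong maximum principle.
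\end{proof}

The next result is where the argument of \cite{cc,dgm} enters. The limit domain may have flat parts.

\begin{proposition}\label{closed}
Let $v_j$ be simple solutions in ovals $D_j$, each admitting a variation with $y_j\ge0$ and $\eta_j>0$ in $D_j$. Let $v$ solve \eqref{pb} in a convex $C^{2,\delta}$ domain $D$. Suppose that $v_j\circ\Psi_j\to v$ in $C^2(\overline D)$, for diffeomorphisms $\Psi_j:\overline D\to\overline D_j$ converging to the identity in $C^2$. Then $v$ has exactly one critical point $A$, it is nondegenerate, $T\ne0$ in $D\setminus\{A\}$, and $\mu_2>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the zeros of $T$.}
For each $v_j$ the minimum of $P$ is on the boundary, so $P>0$ in $\overline D$. Normalize $\eta_j$ at one point. By Harnack's inequality, a subsequence converges locally smoothly to a positive solution of $L^*\eta=0$ in $D$. Hence the quadratic form of $-P^{-2}L^*$ is nonnegative on $H^1_0(D)$.

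Fix $e\ne0$. Suppose that $v_e$ vanishes on the whole boundary of one of its nodal domains. Its restriction to that domain, extended by zero, minimizes the form and so solves $L^*\eta=0$. This contradicts unique continuation, since $v_e$ changes sign.

By convexity, each of the sets $\{v_e>0\}$ and $\{v_e<0\}$ meets $\partial D$ in one arc. Thus $v_e$ has exactly two nodal domains. At an interior point where $v_e$ and $\nabla v_e$ vanish, at least four sectors of alternating sign would meet, and the Jordan curve theorem would give a third nodal domain. So there is no such point.

Consequently all critical points of $v$ are nondegenerate, and by Lemma \ref{Tlem}(iv) they are the only zeros of $T$ in $D$. Each of them persists for $v_j$, so there is just one.

\emph{Step 2: an inequality for $v_j$.}
We drop the index $j$. Let $n=|T|^2/g^3=g|\nabla\theta|^2$, and take $\varphi\in C_c^\infty(D\setminus\{A\})$ with $\int\varphi n\,dx=0$. Extend $\psi=\varphi/g$ by zero to $0<P<P_0$, and set
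\[
V=\int_0^P\psi\,dP,\qquad\hat\psi=P\psi-V,\qquad\mathfrak m(\psi)=\int(\psi_\theta^2-\psi^2)\,d\theta .
\]
By Lemma \ref{Tlem}(i) and \eqref{xP},
\[
\cQ(\varphi)=\iint(g^4\psi_P^2+\psi_\theta^2-\psi^2)\,dP\,d\theta .
\]
Moreover $\hat\psi_P=P\psi_P$ and $P^{-2}\mathfrak m(\hat\psi)=\mathfrak m(\psi)-\partial_P(\mathfrak m(V)/P)$. Hence
\[
\cQ(\varphi)=\iint P^{-2}\big(g^4\hat\psi_P^2+\hat\psi_\theta^2-\hat\psi^2\big)\,dP\,d\theta+\frac{\mathfrak m(V(P_A,\cdot))}{P_A}.
\]
The condition on $\varphi$ says that $V(P_A,\cdot)$ has mean zero. So the last term is nonnegative by Wirtinger's inequality.

Write $\hat\psi=w^*z$ and integrate by parts using \eqref{dual}. The boundary term near $P=P_A$ has the sign of $w^*w^*_P\ge0$. We obtain
\begin{equation}\label{picone}
\cQ(\varphi)\ge\int_D\frac{\eta^2}{P^2}|\nabla z|^2dx,\qquad\psi_P=yz+\frac{w^*}Pz_P .
\end{equation}

\emph{Step 3: $\mu_2>0$.}
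Otherwise there is $\varphi\ne0$, in the span of the first two eigenfunctions, with $\cQ(\varphi)\le0$ and $\int\varphi n=0$. We have $n_j\le C/|x-A_j|$, so $n_j\to n$ in $L^{3/2}$. Since points have zero capacity, there are $\varphi_j$ as in Step 2 converging to $\varphi$ in $H^1$.

By \eqref{picone}, there are constants $c_j$ such that $z_j-c_j\to0$ in $H^1_{\rm loc}(D\setminus\{A\})$. Passing to a subsequence and changing the sign of $\varphi$ if necessary, we may assume $c_j\ge0$. The functions $w_j^*$ and $y_j\ge0$ are locally bounded in $D\setminus\{A\}$. So the second formula in \eqref{picone} gives, in the limit,
\[
\nabla(\varphi/g)\cdot\nabla P\ge0\quad\text{in }D\setminus\{A\}.
\]

Suppose that $\varphi<0$ at some point other than $A$, and follow the flow of $-\nabla P$ from there. Both $\varphi/g$ and $P$ are nonincreasing along it. The trajectory therefore stays in a compact subset of $D\setminus\{A\}$, which is impossible since $\nabla P\ne0$ there. Thus $\varphi\ge0$, against $\int\varphi n=0$.
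\end{proof}

\begin{lemma}\label{bounds}
Let $v$ be a simple solution with flux $k$. Then
\[
\rho^{-1}(\min k)\le a(v,\nabla v)\le\rho^{-1}(\max k)\quad\text{in }\overline D .
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is not radial about any point. Away from $A$, the function $a(v,\nabla v)$ has no interior local extremum. This is Lemma \ref{contact} with $e=0$ and $\Theta=\pm a$, since $\nabla_\xi a\ne0$ for $\xi\ne0$.

Near $\xi=0$ we have $a=t+|\xi|^2/f(t)+O(|\xi|^4)$. Apply \eqref{H} to $v$ and $U_{t_A}$ at $A$. We get
\[
a(v,\nabla v)-t_A=(1-d)H+\frac{|\nabla H|^2}{f(t_A)}+o(|x|^d).
\]
This changes sign if $d\ge3$. If $d=2$, let $l_1\ne l_2$ be the eigenvalues of $-D^2v(A)$. They are positive with sum $f(t_A)$. The quadratic part is then $\sum_i l_i\big(l_i/f(t_A)-\frac12\big)x_i^2$, which is indefinite.

Hence the extrema are attained on $\partial D$. There $\nabla_\xi a=-c\nu$ with $c>0$. Also $\nabla[a(v,\nabla v)]=(D^2v-D^2U)\nabla_\xi a$, where $U$ is the translate of $U_a$ with the same jet. The matrix $D^2v-D^2U$ is trace free, so
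\[
\partial_\nu[a(v,\nabla v)]=c\,(v_{\tau\tau}-U_{\tau\tau})=c\,g\,(1/R_a-\kappa).
\]
At a maximum point this gives $k=P/\kappa\ge PR_a=\rho(a)$. At a minimum point it gives the reverse inequality.
\end{proof}

\begin{proposition}\label{family}
If $a$ is a Dirichlet value, then $U_a$ is a model. Let $k\in C^{1,\delta}$ be centered, $0<\eps<\min k$, and $a_\eps=\rho^{-1}(\eps)$. Then there is a $C^1$ family of models $v_\sigma$, $\sigma\ge0$, with
\[
v_0=U_{a_\eps},\qquad\text{flux of }v_\sigma=\eps+\sigma(k-\eps).
\]
Each jet with $t\ge0$, $P>0$ and $a(t,\xi)\ge a_\eps$ is attained by exactly one $v_\sigma$, at exactly one point. This point and $\sigma$ are $C^1$ functions of the jet.
\end{proposition}

\begin{proof}
\emph{Step 1: radial models.}
Clearly $U_a$ is simple. By Lemma \ref{rad}(i), Proposition \ref{closed} applies to the constant sequence $U_a$, so $\mu_2>0$. By \eqref{lin}, $\omega=g^4y>0$ satisfies $\cL\omega=0$. Therefore $\omega Z_P-Z\omega_P$ is decreasing in $P$, and it tends to $0$ at $P_A$. So $Z/\omega$ is increasing in $P$. On the boundary $Z=\beta\rho+(1-\beta)PR_a>0$. Hence $Z>0$.

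\emph{Step 2: continuation.}
By Lemma \ref{pos} the family starts, and it can be continued past any model. On a bounded interval of $\sigma$, Lemmas \ref{bounds} and \ref{rad}(iii) bound $v_\sigma$ from above. They also bound its boundary gradient from above and below. Thus $h+h''$, which is the flux divided by $g^2/2$, lies between two positive constants.

Up to translations, the domains are then uniformly $C^{1,1}$, and the solutions are bounded in $C^{1,\delta}$. Using the relation between $h+h''$ and $g$ twice more, together with the Schauder estimates, we bound $h$ and $v_\sigma$ in $C^{3,\delta}$.

Let $v$ be a limit of such solutions. It solves \eqref{pb} in an oval, on whose boundary $T\cdot\nu>0$. By Lemma \ref{pos} and Proposition \ref{closed}, $v$ is simple and $\mu_2>0$. Moreover $Z\ge0$. An interior zero of $Z$ contradicts Lemma \ref{Zlem}(i). At a boundary zero, Lemma \ref{Zlem}(ii) would give $Z_P<0$, which is also impossible. So $v$ is a model, and the family exists for all $\sigma\ge0$.

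\emph{Step 3: ordering.}
The jets of $v_\sigma$ form the graph $t=v_\sigma(P,\theta)$ over $P_0(\theta)\le P\le P_A$. Since $\dot k=k-\eps>0$, Lemma \ref{pos} and \eqref{lin} show that $P_0(\theta)$ and $P_A$ increase strictly with $\sigma$. They also show that $\partial_\sigma v_\sigma(P,\theta)<0$ for $P<P_A$. By Lemmas \ref{bounds} and \ref{rad}(iii), $P_0\to\infty$ as $\sigma\to\infty$. Hence these graphs sweep out, exactly once, the jets lying on or outside the graph of $U_{a_\eps}$.

The map from $(\sigma,x)$ to the jet is $C^1$ up to the boundary. Its differential is invertible: away from $A$ because $y>0$, and at $A$ because $\phi(A)>0$ and $\det D^2v_\sigma(A)\ne0$.
\end{proof}

\section{Proof of the main theorem}\label{s3}

We begin with boundaries of positive curvature.

\begin{theorem}\label{oval}
Every solution of \eqref{pb} in an oval is a model.
\end{theorem}

Let $u$ be a solution in an oval $\Om$, with flux $k$. By Lemma \ref{rad}(iii) we can choose $0<\eps<\min k$ so small that $a(u,\nabla u)>a_\eps$ on $\partial\Om$. Let $v_\sigma$ be the family of Proposition \ref{family}.

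Let $\Gamma_1(\theta)$ be a closed convex curve surrounding the origin, with $\Gamma_1'=(k-\eps)\tau$. We normalize the potentials by their boundary values:
\[
X_u=\eps\nu+\Gamma_1,\qquad X_{v_\sigma}=\eps\nu+\sigma\Gamma_1 .
\]

We call \emph{leaves} the functions $U_a$ with $t_*<a\le a_\eps$ and $v_\sigma$ with $\sigma\ge0$. Each jet with $t\geq0$ and $P>0$ is attained by exactly one leaf, at exactly one point. Let $\cX(t,\xi)$ be the value of the potential of that leaf at that point. The map $\cX$ is continuous, and it is $C^1$ on each side of the jets of $v_0$.

Let $s$ be the parameter of the leaves, that is, $a$ or $\sigma$. Consider a variation $(ds,dx)$ of the leaf and the point which keeps $t$ fixed. If $\xi\ne0$ this means $\nu\cdot dx=w\,ds$, and \eqref{X} gives
\begin{equation}\label{dX}
\nu\cdot d\cX=w^*ds,\qquad\text{while } d\cX=P\tau\ \text{ for }(ds,dx)=(0,\tau).
\end{equation}
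If $\xi=0$, then $ds=0$ and $D_\xi\cX=P(D^2v)^{-1}$, where $v$ is the leaf. Since $w^*>0$, the matrix $D_\xi\cX$ is everywhere invertible. By connectedness,
\begin{equation}\label{det}
\det D_\xi\cX>0 .
\end{equation}

For $0\le t\le t_*$ put
\[
g_0(t)=\sqrt{-2F(t)},\qquad\Lambda(t)=\int_0^tg_0 .
\]
Set $\ell=\Lambda(t_0(a))$ on the leaf $U_a$, and $\ell=0$ on the leaves $v_\sigma$. By Lemma \ref{rad}(ii), $t_0(a)$ is continuous and nonincreasing. As $a\downarrow t_*$ we have $t_0(a)\to t_*$ and $R_a\to0$.

Where $t_0(a)>0$, we differentiate the identity $(rP)(t_0(a),a)=0$ and use \eqref{ode}. This gives $\ell'(a)=-w^*(t_0(a),a)$. Since $w^*$ is positive and strictly increasing in $t$, we conclude that $\ell$ is locally Lipschitz and that
\begin{equation}\label{ell}
|d\ell/ds|<w^*,\quad\text{locally uniformly at jets with }t>0,\ P>0,\ \xi\ne0 .
\end{equation}

For a unit vector $e$ and $t>0$ define
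\[
\Theta_e(t,\xi)=\begin{cases}-\cX\cdot e-\ell&\text{if }P>0,\\-\Lambda(t)&\text{if }P\le0,\end{cases}
\qquad\Phi_e=X_u\cdot e+\Theta_e(u,\nabla u).
\]
As a jet with $P>0$ approaches a jet $(t,\xi)$ with $P=0$, we have $\cX=rP\nu\to0$ and $t_0\to t$. So $\Phi_e$ is continuous, and it extends continuously to $\overline\Om$. Theorem \ref{oval} rests on the following lemma.

\begin{lemma}\label{nomax}
If $u$ is not a model, then $\Phi_e$ has no local maximum in $\Om$.
\end{lemma}

\begin{proof}
Let $x_0\in\Om$. We distinguish four cases, according to the jet of $u$ at $x_0$.

\emph{Case 1: $P>0$.}
Let $v$ be the translate of the leaf having this jet at $x_0$. Then $X_v\cdot e+\Theta_e(v,\nabla v)$ is constant near $x_0$.

Suppose that $u=v$ near $x_0$. If $v$ is a translate of some $v_\sigma$, then by analyticity the two functions agree on the intersection of their convex domains, so the domains coincide. If $v$ is a translate of some $U_a$, then $u$ is radial, $\Om$ is a disc and $a$ is a Dirichlet value. In both cases $u$ would be a model.

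So $u\not\equiv v$, and it suffices to find a vector $b$ as in Lemma \ref{contact}. There are three possibilities.
\begin{itemize}
\item If $\xi=0$, then $\nabla_\xi\Theta_e$ is close to $-P(D^2v)^{-1}e\ne0$ at nearby jets.
\item If $\xi\ne0$ and $\tau\cdot e\ne0$, take $b=\pm D^2v\,\tau$. This direction is tangent to the leaf, and by \eqref{dX} the derivative of $\Theta_e$ along it is close to $\mp P\,\tau\cdot e\neq0$.
\item If $e=\pm\nu$, take $b$ transversal to the leaf. By \eqref{dX}, the derivative of $\Theta_e$ along $b$ is close to $-(\pm w^*+d\ell/ds)\,\partial_bs$. By \eqref{ell} this has a fixed sign and stays away from zero.
\end{itemize}
On the leaf $v_0$, each choice works for both one-sided derivatives.

\emph{Case 2: $P<0$.}
Near $x_0$, $\Phi_e$ coincides with $\tilde\Phi=X_u\cdot e-\Lambda(u)$. In complex notation, \eqref{X} gives
\begin{equation}\label{square}
\nabla\tilde\Phi=-\tfrac12\,\bar e\,\psi^2,\qquad\text{where }\psi=\nabla u+g_0(u)e .
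\end{equation}
Since $g<g_0(u)$, this gradient does not vanish.

\emph{Case 3: $P=0$ and $\nabla u\ne0$.}
Here $0<u(x_0)<t_*$ and $g=g_0(u)$ at $x_0$.

Suppose first that $\nu\ne e$. Then $\nabla\tilde\Phi(x_0)\ne0$, so it is enough to check that $\Phi_e\ge\tilde\Phi$ near $x_0$. Where $P\le0$ the two functions are equal. At nearby jets with $P>0$, \eqref{ode} gives
\[
rP=\int_{t_0}^t\Big(\frac g2-\frac Fg\Big)=(1+o(1))\big(\Lambda(t)-\Lambda(t_0)\big).
\]
Hence $\Phi_e-\tilde\Phi=\Lambda(t)-\Lambda(t_0)-rP\,\nu\cdot e\ge0$.

Suppose now that $\nu=e$. Then $u$ has at $x_0$ the jet of a one-dimensional solution $V(x\cdot e)$ with $V'=-g_0(V)$. Clearly $u$ is not this solution, so \eqref{H} applies. On the ray $x=x_0+r\zeta$, $|\zeta|=1$, we get
\[
\psi=r^{d-1}\psi_0+O(r^d),\qquad\psi_0=c\,\bar\zeta^{\,d-1},\quad c\in\mathbb C\setminus\{0\}.
\]
We have $P=-g_0(u)\,e\cdot\psi+\frac12|\psi|^2$. So $P<0$ for small $r$ whenever $\mathrm{Re}(\bar e\psi_0)>0$, and this holds on an arc of directions $\zeta$ of length $\pi/(d-1)$.

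On this arc the argument of $\bar\zeta\bar e\psi_0^2$ varies by $(2d-1)\pi/(d-1)>2\pi$. So for some $\zeta$ in the arc its real part is negative. By \eqref{square}, $\Phi_e=\tilde\Phi$ increases strictly along that ray.

\emph{Case 4: $P=0$ and $\nabla u=0$.}
Here $u(x_0)=t_*$ and $\Delta u(x_0)<0$. Let $\zeta$ be a unit eigenvector of $D^2u(x_0)$ with negative eigenvalue, and let $x_\pm=x_0\pm\varrho\zeta$ with $\varrho$ small. Then $\Lambda(t_*)-\Lambda(u(x_\pm))\ge c\varrho^3$ with $c>0$.

Extend $\cX$ by zero to $\{P\le0\}$. Since $t_0\le t$, we have $\Theta_e\ge-\cX\cdot e-\Lambda(t)$ for $t\le t_*$. Near $x_0$ we have $DX_u=O(|x-x_0|^2)$, so
\[
X_u(x_+)+X_u(x_-)-2X_u(x_0)=O(\varrho^4).
\]
Near the jet $(t_*,0)$,
\[
\cX=-\frac{2+o(1)}{f(t_*)}\,\max\{P,0\}\,\xi .
\]
Moreover $P(x_\pm)=c'\varrho^2+O(\varrho^3)$ for some $c'\in\R$, and $\nabla u(x_\pm)=\pm\varrho D^2u(x_0)\zeta+O(\varrho^2)$. So the values of $\cX$ at $x_+$ and $x_-$ add up to $o(\varrho^3)$. Altogether
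\[
\Phi_e(x_+)+\Phi_e(x_-)-2\Phi_e(x_0)\ge2c\varrho^3-o(\varrho^3)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{oval}]
Suppose that $u$ is not a model. Near $\partial\Om$ the jets of $u$ lie on leaves $v_\sigma$ with $\sigma>0$. There $\Phi_e=G\cdot e$, where $G=X_u-\cX(u,\nabla u)$ is of class $C^1$ up to the boundary.

The jet of $u$ at the boundary point with normal angle $\theta$ is attained by some $v_{\sigma(\theta)}$, at its own boundary point with the same normal. Therefore
\begin{equation}\label{G}
G=(1-\sigma(\theta))\,\Gamma_1(\theta)\quad\text{on }\partial\Om .
\end{equation}
Let $M=\max_{\partial\Om}|G|$. By Lemma \ref{nomax}, $\Phi_e<M$ in $\Om$ for every unit vector $e$. Hence $|G|<M$ at interior points near $\partial\Om$, and in particular $M>0$.

Let $x_1\in\partial\Om$ satisfy $|G(x_1)|=M$, and put $e=G(x_1)/M$. At $x_1$ we have $\partial_\nu G\cdot e\ge0$ and $\partial_\tau G=c\,e^\perp$ for some $c\in\R$. By \eqref{G},
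\[
\det(G,G')=(1-\sigma)^2(k-\eps)\,\Gamma_1\cdot\nu>0,
\]
so $c>0$. It follows that $DG(x_1)\ne0$ and
\[
\det DG(x_1)=c\,\partial_\nu G\cdot e\ge0 .
\]

On the other hand, let $v$ be the translate of the leaf with the same jet as $u$ at $x_1$. We have $\cX(v,\nabla v)=X_v$, and $DX_u=DX_v$ at $x_1$. Thus
\[
DG(x_1)=-D_\xi\cX\,\big(D^2u-D^2v\big)(x_1).
\]
The matrix $D^2u-D^2v$ is symmetric, trace free and nonzero, so its determinant is negative. By \eqref{det}, $\det DG(x_1)<0$. This is a contradiction.
\end{proof}

We now allow the curvature to vanish.

\begin{theorem}\label{flat}
Let $\Om$ be smooth, bounded and convex, and let $u$ solve \eqref{pb}. Then $\mu_1<0<\mu_2$, and $u$ has exactly one critical point, which is a nondegenerate maximum.
\end{theorem}

\begin{proof}
We approximate $u$ by solutions in ovals, as in \cite{cl,bc}. Assume $0\in\Om$ and write $\partial\Om$ in polar coordinates as $|x|=1/\chi(\vartheta)$. The curvature has the sign of $\chi+\chi''\ge0$. Fix a closed arc on which $\chi+\chi''>0$.

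Let $\phi_1,\dots,\phi_l$ be a basis of the kernel of the linearized Dirichlet problem, which may be trivial. By unique continuation, the functions $\partial_\nu\phi_j$ are linearly independent on the arc. Hence there are smooth functions $\chi_1,\dots,\chi_l$ supported in the arc such that the matrix
\[
\Big(\int_{\partial\Om}V_i\,g\,\partial_\nu\phi_j\Big)_{i,j}
\]
is invertible. Here $V_i$ is the normal velocity of the boundary produced by the variation $\chi_i$ of $\chi$.

Consider the domains defined by $\chi+s+\sum_i b_i\chi_i$, and pull the equation $-\Delta v=v_+^p-v$ back to $\Om$. By the Fredholm alternative and the choice of the $\chi_i$, its derivative with respect to $(v,b)$ at $v=u$, $b=0$, $s=0$ is surjective. So for small $s>0$ there are solutions $u_s$, with $b(s)\to0$, which converge to $u$ in $C^{2,\delta}$. They are positive by the maximum principle, and their domains are ovals.

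By Theorem \ref{oval} each $u_s$ is a model. Lemma \ref{pos}, with $\dot k=1$, provides the variations required in Proposition \ref{closed}. That proposition gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The solutions of \eqref{pb} are the nonzero fixed points of the compact map $\mathcal K(u)=(1-\Delta)^{-1}u_+^p$ on $C(\overline\Om)$. By the a priori estimates of de Figueiredo, Lions and Nussbaum \cite{dln}, they form a bounded set, and the Leray--Schauder degree of $\mathrm{Id}-\mathcal K$ on a large ball is $0$.

The trivial fixed point has index $1$. By Theorem \ref{flat}, every other fixed point is nondegenerate with Morse index one, so it is isolated and has index $-1$. Hence
\[
0=1-\sharp\{\text{solutions of \eqref{pb}}\}.
\]
The remaining assertions are contained in Theorem \ref{flat}.
\end{proof}

\end{document}
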